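# Characters of simple modules are Lorentzian, and Littlewood–Richardson coefficients are log-concave along roots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the character of every simple highest weight module of $\mathfrak{sl}_n(\mathbb C)$ is a denormalized Lorentzian Laurent series in the sense of Leake and Mohammadi Yekta. This settles Conjectures 10 and 12 of Huh, Matherne, Mészáros and St. Dizier, and their extension by Khare, Matherne and St. Dizier. The proof uses no character formula and works over any field, so it also covers restricted simple $GL_n$-modules in characteristic $p$. The same method shows that Okounkov's log-concavity conjecture for Littlewood–Richardson coefficients, which is false in general, holds in every root direction.

## 1. Introduction

### 1.1. The problem

Call a real symmetric matrix *hyperbolic* if it has at most one positive eigenvalue. A set $S\subseteq\mathbb Z^n$ is *M-convex* if, whenever $\alpha,\beta\in S$ and $\alpha_i>\beta_i$, there is $j$ with $\alpha_j<\beta_j$ and $\alpha-e_i+e_j\in S$. This is equivalent to the symmetric exchange axiom [Mu, Ch. 4].

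A homogeneous polynomial of degree $d$ with nonnegative coefficients is *Lorentzian* if its support is M-convex and all its partial derivatives of order $d-2$ have hyperbolic Hessians [BH, Theorem 2.25]. The zero polynomial counts as Lorentzian.

For a homogeneous series $f=\sum_{\mu\in\mathbb Z^n}f_\mu x^\mu$ with nonnegative coefficients, put $N(f)=\sum_{\mu\in\mathbb N^n}f_\mu x^\mu/\mu!$. Following Leake and Mohammadi Yekta [LMY], call $f$ a *denormalized Lorentzian (DL) Laurent series* if $N(x^\delta f)$ is Lorentzian for every $\delta\in\mathbb N^n$.

Let $L(\lambda)$ be the simple $\mathfrak{sl}_n(\mathbb C)$-module of highest weight $\lambda$. Huh, Matherne, Mészáros and St. Dizier made two conjectures for every integral $\lambda$, dominant or not [HMMS, Conjectures 10 and 12]:

* The weight multiplicities of $L(\lambda)$ are log-concave along every root direction.
* More strongly, $\sum_\mu \dim L(\lambda)_\mu\,x^{\mu-\lambda}$ is, in the terminology above, a DL Laurent series.

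Khare, Matherne and St. Dizier extended the second conjecture to all complex weights and to direct sums of special linear Lie algebras [KMS, Conjecture 1.9]. In general these multiplicities are alternating sums involving Kazhdan–Lusztig polynomials.

### 1.2. Previous results

The conjectures were proved in [HMMS] for finite-dimensional modules and for simple Verma modules. The best previous result that I know of is [KMS, Theorem 1.5], which says that characters of parabolic Verma modules are DL. It settles the conjectures when $L(\lambda)$ is itself a parabolic Verma module.

Capacity bounds for weight multiplicities were obtained for parabolic Verma modules in [LMY] and for finite-dimensional modules in [LZ]. Log-concavity fails for some non-simple highest weight modules [KMS], and for some simple modules of $\mathfrak{sp}_4$ [HMMS].

Other conjectures of [HMMS] were settled in 2026. They concern skew Schur polynomials [ND, Zh], Schur $P$-polynomials [ND], and Schubert, key and Grothendieck polynomials [CF]. Those theorems do not cover general simple highest weight modules.

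Okounkov [Ok] conjectured that $\log c_{\lambda\mu}^\nu$ is a concave function of $(\lambda,\mu,\nu)$. Chindris, Derksen and Weyman [CDW] disproved this. Log-concavity along root directions was known for Kostka numbers [HMMS] and skew Kostka numbers [ND, Zh], as functions of the content. It was also known for partial sums of two-row Littlewood–Richardson coefficients [ND, Theorem 1.6]. An approximate form of Okounkov's conjecture holds deep inside the Littlewood–Richardson cone [Na].

### 1.3. New results

**Theorem A.** *Let $\mathfrak g=\bigoplus_t\mathfrak{sl}_{n_t}(\mathbb C)$, let $n=\sum_t n_t$, and let $Q\subset\mathbb Z^n$ be the root lattice. Let $L$ be a simple weight $\mathfrak g$-module with finite-dimensional weight spaces, and let $\lambda$ be one of its weights. Then*
$$\operatorname{ch}L=\sum_{\beta\in Q}\dim L_{\lambda+\beta}\;x^\beta$$
*is a DL Laurent series. In particular,*
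$$(\dim L_\mu)^2\ge\dim L_{\mu+\alpha}\cdot\dim L_{\mu-\alpha}$$
*for every $\mu$ and every root $\alpha$.*

Taking $L=L(\lambda)$ proves all three conjectures of §1.1. Theorem A is a case of a more general statement, for which we need a definition.

Let $\Bbbk$ be any field. Call a $\mathbb Z^n$-graded unital $\Bbbk$-algebra $A$ *root-generated* if it has a set of homogeneous generators, possibly infinite, with the following properties.

1. Each generator $g$ has weight $e_i-e_j$ for some $i,j$, where $i=j$ is allowed.
2. Each generator has an assigned *degree* $d(g)\in\mathbb N$. The degree of a word in the generators is the sum of the degrees of its letters.
3. For any generators $g,h$ there is $q\in\Bbbk^\times$ such that $gh-q\,hg$ is a linear combination of words of degree less than $d(g)+d(h)$.

**Theorem B.** *Let $A$ be root-generated. Let $M=\bigoplus_{\mu\in\mathbb Z^n}M_\mu$ be a graded $A$-module with finite-dimensional components and no graded submodules other than $0$ and $M$. Then $\sum_\mu\dim M_\mu\,x^\mu$ is a DL Laurent series.*

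Section 4 applies this in characteristic $p$, to Lie superalgebras and to Yangians. It also gives capacity bounds for every $L(\lambda)$.

For the last result, fix $n\ge1$ and $r\ge2$. Call $\gamma=(\gamma^1,\dots,\gamma^r)\in(\mathbb Z^n)^r=\mathbb Z^{rn}$ *dominant* if each $\gamma^s$ is weakly decreasing. Write $S_\lambda V$ for the simple $GL(V)$-module of highest weight $\lambda$. Put
$$c(\gamma)=\dim\big(S_{\gamma^1}\mathbb C^n\otimes\dots\otimes S_{\gamma^r}\mathbb C^n\big)^{GL_n}$$
if $\gamma$ is dominant, and $c(\gamma)=0$ otherwise. An index $a\in\{1,\dots,rn\}$ is *addable* for a dominant $\gamma$ if $\gamma+e_a$ is dominant.

**Theorem C.** *For dominant $\gamma$, the matrix $\big(c(\gamma+e_a+e_b)\big)_{a,b\text{ addable}}$ is hyperbolic. Consequently, for all $\gamma\in\mathbb Z^{rn}$ and all indices $a,b$,*
$$c(\gamma)^2\ge c(\gamma+e_a-e_b)\,c(\gamma-e_a+e_b).$$

Since $c_{\lambda\mu}^\nu=c(\lambda,\mu,(-\nu_n,\dots,-\nu_1))$, the square $(c_{\lambda\mu}^\nu)^2$ is at least each of the products
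$$c_{\lambda\mu}^{\nu+e_i-e_j}\,c_{\lambda\mu}^{\nu-e_i+e_j},\qquad c_{\lambda+e_i-e_j,\,\mu}^{\nu}\,c_{\lambda-e_i+e_j,\,\mu}^{\nu},$$
$$c_{\lambda+e_i,\,\mu-e_j}^{\nu}\,c_{\lambda-e_i,\,\mu+e_j}^{\nu},\qquad c_{\lambda+e_i,\,\mu}^{\nu+e_j}\,c_{\lambda-e_i,\,\mu}^{\nu-e_j}.$$
There is no restriction on the shapes.

### 1.4. Method

In [LMY], a whole infinite character is treated as one Lorentzian object. Its coefficients are then controlled by the capacity, an optimization over rescalings of the variables. We adopt this terminology and apply the capacity bound in Corollary 4.2. Our proof of the Lorentzian property itself also uses an optimization.

Our optimization runs over filtrations of a finite-dimensional piece of the module, which serve as discrete rescalings of a basis. Simplicity makes the optimum finite. At the optimum, the associated graded space is semistable and carries two families of operators that commute up to scalars. This forces a Hodge index inequality.

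The optimization step is a version of Langton's semistable reduction [La], as adapted to connections by Simpson [Si]. The stability notion is King's [Ki], and the second step uses the standard construction of Harder–Narasimhan filtrations. The setup in Section 2 is modelled on the wreath product algebras of Gan and Ginzburg [GG].

## 2. A Hodge index theorem

A *two-strand system* over a field $\Bbbk$ consists of the following data.

* A finite set $I$ and a finite-dimensional space $W=\bigoplus_{i,j\in I}W_{ij}$, with projections $\pi_{ij}$.
* A linear map $\sigma:W\to W$ with $\sigma^2=1$ and $\sigma W_{ij}=W_{ji}$.
* A set of arrows $u:i\to i'$ between elements of $I$, possibly infinite. Each arrow has a degree $d(u)\in\mathbb N$ and an operator $X_u$ on $W$. For every $j$, this operator maps $W_{ij}$ into $W_{i'j}$ and kills $W_{lj}$ for $l\ne i$.

Put $Y_u=\sigma X_u\sigma$. Thus $X_u$ moves the first index and $Y_u$ moves the second.

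Give $\sigma$ and the $\pi_{ij}$ degree $0$, and give $X_u$ degree $d(u)$. Let $B_d\subseteq\operatorname{End}W$ be the span of the products of these operators of total degree at most $d$. Put $B_{-1}=0$ and $B=\bigcup_dB_d$.

**Theorem 2.1.** *Suppose that a two-strand system satisfies both of the following conditions.*

* **(C)** *For any arrows $u,v$ there is $q\in\Bbbk^\times$ with $X_uY_v-qY_vX_u\in B_{d(u)+d(v)-1}$.*
* **(S)** *$Bw=W$ for every nonzero $w\in W$.*

*Then the matrix $H_{ij}=\dim W_{ij}$ is hyperbolic.*

**Proof.** We show that, for $a\in\mathbb Z^I$,
$$\sum_{i,j}a_iH_{ij}=0\quad\Longrightarrow\quad\sum_{i,j}a_ia_jH_{ij}\le0.\tag{1}$$
By scaling and density, (1) makes $H$ negative semidefinite on a real subspace of codimension at most one. This proves the theorem.

Fix $a$ as in (1). For a finite-dimensional space $U$ graded by $I\times I$, put
$$\theta_1(U)=\sum_{i,j}a_i\dim U_{ij},\qquad\theta_2(U)=\sum_{i,j}a_j\dim U_{ij},\qquad\theta=\theta_1+\theta_2.$$
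Since $H$ is symmetric, $\theta_1(W)=\theta_2(W)=0$.

*Step 1: an optimal filtration.* Call an increasing filtration $(F_r)_{r\in\mathbb Z}$ of $W$ *admissible* if $F_r=0$ for $r\ll0$, $F_r=W$ for $r\gg0$, and $B_dF_r\subseteq F_{r+d}$ for all $d\geq 0$ and all $r$. One example is given by $F_r=0$ for $r<0$ and $F_r=W$ for $r\ge0$. Each $F_r$ is stable under the $\pi_{ij}$, so we may define
$$\Theta(F)=\sum_{r\in\mathbb Z}\theta(F_r)\in\mathbb Z.$$

Since $B$ is finite-dimensional, $B=B_D$ for some $D\ge0$. By (S), $F_r\neq0$ implies $F_{r+D}=W$. So at most $D$ of the spaces $F_r$ differ from both $0$ and $W$, and only these contribute to $\Theta(F)$. Hence $\Theta$ is bounded. Choose an admissible $F$ that maximizes it.

Let $\overline W=\bigoplus_rF_r/F_{r-1}$. It is graded by triples $(r,i,j)$, and "homogeneous" will refer to this grading. It carries induced operators $\overline\sigma$, $\overline X_u$ and $\overline Y_u$, where the last two raise $r$ by $d(u)$. By (C),
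$$\overline X_u\overline Y_v=q\,\overline Y_v\overline X_u\qquad\text{for some }q=q(u,v)\ne0.\tag{2}$$
We claim that
$$\theta(U)\le0\ \text{ for every homogeneous }U\subseteq\overline W\text{ stable under all }\overline X_u\text{ and }\overline Y_u.\tag{3}$$

First suppose that $U$ is also stable under $\overline\sigma$. Let $F'_r\subseteq F_r$ be the preimage of the component $U_r\subseteq F_r/F_{r-1}$. The stability of $U$ makes $F'$ admissible. Since $\theta(F'_r)=\theta(F_{r-1})+\theta(U_r)$, we have $\Theta(F')=\Theta(F)+\theta(U)$. Maximality gives $\theta(U)\le0$.

In general, apply this case to $U+\overline\sigma U$ and $U\cap\overline\sigma U$. Since $\theta(\overline\sigma U)=\theta(U)$, we get
$$2\theta(U)=\theta(U+\overline\sigma U)+\theta(U\cap\overline\sigma U)\le0.$$
This proves (3).

*Step 2: optimal subspaces for the first strand.* Let $\mathcal U$ be the set of homogeneous subspaces of $\overline W$ that are stable under all $\overline X_u$. For $t\in\mathbb R$ put
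$$\varphi_t(U)=\theta_1(U)-t\dim U.$$
This function takes finitely many values on $\mathcal U$. Let $U^{(t)}\in\mathcal U$ be a maximizer of least dimension.

We claim that $U=U^{(t)}$ is stable under each $Y=\overline Y_v$. Put
$$U'=\{w\in U:Yw\in U\},\qquad U''=U+YU.$$
Both spaces are homogeneous, and both lie in $\mathcal U$ by (2). The map $Y$ induces an isomorphism $U/U'\to U''/U$ that preserves the first index $i$. Therefore
$$\varphi_t(U)-\varphi_t(U')=\varphi_t(U'')-\varphi_t(U)\le0.$$
So $U'$ is also a maximizer. Minimality of the dimension gives $U'=U$, which proves the claim.

Next we check that $\theta_1(U^{(t)})\ge0$. For $t\ge0$, comparison with the zero subspace gives $\theta_1(U^{(t)})\ge t\dim U^{(t)}\ge0$. For $t\le0$, comparison with $\overline W$ gives
$$\theta_1(U^{(t)})\ge-t\,\big(\dim\overline W-\dim U^{(t)}\big)\ge0.$$
Together with (3), this yields
$$\theta_2(U^{(t)})\le-\theta_1(U^{(t)})\le0\qquad\text{for all }t.\tag{4}$$

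*Step 3: integration.* For a homogeneous $U$, write $U_{\bullet j}=\bigoplus_iU_{ij}$. Define
$$g_j(t)=\max\{\varphi_t(U):U\in\mathcal U,\ U\subseteq\overline W_{\bullet j}\}.$$
This is a maximum of finitely many affine functions of $t$.

The operators $\overline X_u$ preserve the second index. So an element of $\mathcal U$ is an independent choice of a stable homogeneous subspace in each $\overline W_{\bullet j}$, and $U^{(t)}_{\bullet j}$ attains $g_j(t)$. Thus $g_j(s)\ge\varphi_s(U^{(t)}_{\bullet j})$ for all $s$, with equality at $s=t$. It follows that
$$g_j'(t)=-\dim U^{(t)}_{\bullet j}$$
for all but finitely many $t$.

Take $T\ge\max_i|a_i|$. Then $g_j(T)=0$ and $g_j(-T)=\sum_i(a_i+T)H_{ij}$. Using $\sum_{i,j}a_jH_{ij}=0$ and (4), we obtain
$$\sum_{i,j}a_ia_jH_{ij}=\sum_ja_j\big(g_j(-T)-g_j(T)\big)=\int_{-T}^{T}\theta_2(U^{(t)})\,dt\le0.$$
This is (1). ∎

We will often use the following consequence of hyperbolicity. If $H$ is hyperbolic with nonnegative entries, then
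$$H_{ij}^2\ge H_{ii}H_{jj},\tag{5}$$
since otherwise $H$ would be positive definite on the span of $e_i$ and $e_j$.

## 3. Proof of Theorem B

Let $A$ and $M$ be as in Theorem B. By taking homogeneous components, we may assume that the lower-degree words in property 3 have the same weight as $gh$. Swapping adjacent letters repeatedly gives the following rule.

**(R)** If $w'$ is a rearrangement of a word $w$, then for some $q\in\Bbbk^\times$ the element $w-qw'$ is a linear combination of words of the same weight as $w$ and of smaller degree.

**Proposition 3.1.** *For every $\mu\in\mathbb Z^n$, the matrix $(\dim M_{\mu+e_i+e_j})_{i,j=1}^n$ is hyperbolic.*

**Proof.** Let $W_{ij}$ be a copy of $M_{\mu+e_i+e_j}$, and let $\sigma:W_{ij}\to W_{ji}$ be the identity of that space. The arrows $i\to i'$ are the words $u$ of weight $e_{i'}-e_i$, with their degrees. The empty word is included when $i=i'$. The operator $X_u:W_{ij}\to W_{i'j}$ is multiplication by $u$.

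Given indices $i,j,i',j'$ and an element $w\in A$ of weight $e_{i'}+e_{j'}-e_i-e_j$, let $[w]$ denote multiplication by $w$ from $W_{ij}$ to $W_{i'j'}$, extended by zero on the other summands.

*Claim: if $w$ is a word, then $[w]\in B_{d(w)}$.*

We use induction on $d(w)$. Form a directed multigraph on $\{1,\dots,n\}$ with one edge $b\to a$ for each letter of $w$ of nonzero weight $e_a-e_b$. Let $Z$ be the set of vertices reachable from $i$, including $i$.

No edge leaves $Z$. Hence the coordinates of the weight of $w$ that are indexed by $Z$ have nonnegative sum. Since $i\in Z$, this forces $i'\in Z$ or $j'\in Z$.

Choose a simple directed path, possibly empty, from $i$ to $i'$ or to $j'$. Let $u$ be a word formed from its letters, and let $v$ be a word formed from the remaining letters of $w$.

* If the path ends at $i'$, then $u:i\to i'$ and $v:j\to j'$ are arrows, and $[uv]=X_uY_v$.
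* If the path ends at $j'$, then $u:i\to j'$ and $v:j\to i'$ are arrows, and $[uv]=\sigma X_uY_v$.

In either case $[uv]\in B_{d(w)}$. By (R), $w$ differs from a multiple of $uv$ by words of the same weight and smaller degree. The claim follows by induction.

Now let $u:i\to i'$ and $v:j\to j'$ be arrows. By (R) and the claim, for a suitable $q\neq0$,
$$X_uY_v-qY_vX_u=[uv-q\,vu]\in B_{d(u)+d(v)-1}.$$
This is (C).

For (S), apply a projection to reduce to a nonzero vector $m\in W_{ij}$. Since $Am=M$, every element of $M_{\mu+e_{i'}+e_{j'}}$ has the form $wm$ with $w\in A$ of weight $e_{i'}+e_{j'}-e_i-e_j$. The claim gives $[w]\in B$, so $Bm=W$. Theorem 2.1 now applies. ∎

The next lemma is a local-to-global exchange argument of a kind familiar from matroid theory (compare [Ma] and [Mu]).

**Lemma 3.2.** *Let $f:\mathbb Z^n\to\mathbb R_{\ge0}$ have support $S$. Suppose that every matrix $(f(\mu+e_i+e_j))_{i,j}$ is hyperbolic. Suppose also that any two points of $S$ are joined by a path in $S$ with steps of the form $e_a-e_c$. Then $S$ is M-convex.*

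**Proof.** Take a shortest such path from $\alpha$ to $\beta$. Say that a step $e_a-e_c$ *adds* $a$ and *subtracts* $c$.

Consider consecutive steps $e_a-e_c$ and $e_b-e_d$, starting at a point $z$. Then $\{a,b\}\cap\{c,d\}=\varnothing$, since otherwise the path could be shortened. We claim that $z+e_a-e_d$ or $z+e_b-e_d$ lies in $S$.

Let $H$ be the matrix at $\mu=z-e_c-e_d$, viewed as a bilinear form. Then $H_{cd}>0$ and $H_{ab}>0$. If the claim fails, then $H_{ca}=H_{cb}=0$. The vector $\xi=e_a+e_b$ has $H(\xi,\xi)>0$, so $H$ is negative semidefinite on its orthogonal complement $\xi^\perp$. But $e_c\in\xi^\perp$ and $H(e_c,e_c)\ge0$. By the Cauchy–Schwarz inequality, $e_c$ is orthogonal to $\xi^\perp$. It is therefore orthogonal to all of $\mathbb R^n=\mathbb R\xi\oplus\xi^\perp$, contradicting $H_{cd}>0$.

So we can interchange the subtracted indices of two consecutive steps, leave all other steps unchanged, and still have a shortest path.

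Suppose that some index were added at one step and subtracted at another. By such interchanges, none involving the adding step, we could make the two steps adjacent. The path could then be shortened, which is impossible. Hence, on every shortest path, the subtracted indices are exactly those $i$ with $\alpha_i>\beta_i$, and the added indices are exactly those $j$ with $\alpha_j<\beta_j$.

Given $i$ with $\alpha_i>\beta_i$, move a subtraction of $i$ to the first step. That step ends at a point $\alpha-e_i+e_j\in S$ with $\alpha_j<\beta_j$. ∎

**Proof of Theorem B.** Put $f_\mu=\dim M_\mu$ and $f=\sum_\mu f_\mu x^\mu$, and let $S$ be the support. If $\alpha,\beta\in S$, then some word maps $M_\alpha$ nontrivially into $M_\beta$. Applying its letters one at a time gives a path in $S$ as in Lemma 3.2. So $f$ is homogeneous, and $S$ is M-convex by Proposition 3.1 and Lemma 3.2.

Fix $\delta\in\mathbb N^n$. The support of $N(x^\delta f)$ is $(S+\delta)\cap\mathbb N^n$. This set is M-convex, because the point $\alpha-e_i+e_j$ in the exchange axiom lies coordinatewise between $\alpha$ and $\beta$.

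Finally, when $\partial^\kappa N(x^\delta f)$ is quadratic, its Hessian is $(f_{\kappa-\delta+e_i+e_j})_{i,j}$. This is hyperbolic by Proposition 3.1. ∎

## 4. Theorem A and further consequences

**Proof of Theorem A.** Take $A=U(\mathfrak g)$. As generators take the root vectors $E_{ij}\in\mathfrak g$ and a basis of the Cartan subalgebra, all of degree $1$. The commutator of two generators is a linear combination of generators, so $A$ is root-generated.

All weights of $L$ lie in $\lambda+Q$. Apply Theorem B with $M_\beta=L_{\lambda+\beta}$ for $\beta\in Q$ and $M_\beta=0$ otherwise. The inequality follows from Proposition 3.1 and (5). ∎

**Corollary 4.1.** *The characters of the following modules, shifted by one of their weights as in Theorem A, are DL Laurent series.*

1. *Simple rational $GL_n$-modules over an algebraically closed field of characteristic $p>0$ whose highest weight is restricted, that is, $0\le\lambda_i-\lambda_{i+1}<p$ for all $i<n$.*
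2. *Simple weight supermodules with finite-dimensional weight spaces over the complex Lie superalgebras $\mathfrak{gl}(r|s)$ and $\mathfrak q(n)$.*
3. *Finite-dimensional simple modules over the complex Yangian $Y(\mathfrak{gl}_n)$, graded by $\mathfrak{gl}_n$-weights.*

**Proof.** (1) By Curtis's theorem [Ja, II.3.15], such a module remains simple over the Lie algebra $\mathfrak{gl}_n$. Grade it by the weights of the diagonal torus and apply Theorem B to $U(\mathfrak{gl}_n)$.

(2) Generate the enveloping algebra by a basis of the Lie superalgebra consisting of weight vectors of pure parity, each of degree $1$. Their weights have the form $e_i-e_j$. Adjoin the parity operator, with weight $0$ and degree $0$. Property 3 holds with $q=\pm1$, and a simple supermodule is a simple module over the enlarged algebra.

(3) Give the generator $t_{ij}^{(r)}$ weight $e_i-e_j$ and degree $r$. With $t_{ij}^{(0)}=\delta_{ij}$, the defining relations [Mo, §1.1] are
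$$[t_{ij}^{(r)},t_{kl}^{(s)}]=\sum_{a=1}^{\min(r,s)}\big(t_{kj}^{(a-1)}t_{il}^{(r+s-a)}-t_{kj}^{(r+s-a)}t_{il}^{(a-1)}\big).$$
The right side has degree $r+s-1$, so Theorem B applies. ∎

The restriction in (1) cannot be dropped: the simple $GL_2$-module of highest weight $(p,0)$ has character $x_1^p+x_2^p$.

Theorem A also makes the capacity bound of [LMY] available for every $L(\lambda)$. Put
$$\operatorname{Cap}_\alpha(f)=\inf_{x\in\mathbb R^n_{>0}}\frac{f(x)}{x^\alpha},\qquad\psi(h)=\frac{h^h}{(h+1)^{h+1}}\ge\frac1{e(h+1)}.$$
We use the following case of [LMY, Theorem 4.14], and only for the next corollary.

> Let $f$ be a DL Laurent series that converges at some point of $\mathbb R^n_{>0}$, and let $f_\alpha>0$. For $2\le i\le n$, let the integer $b_i$ be a lower bound for $\{\beta_i: f_\beta>0,\ \beta_j=\alpha_j\text{ for all }j>i\}$. Then $f_\alpha\ge\operatorname{Cap}_\alpha(f)\prod_{i=2}^n\psi(\alpha_i-b_i)$.

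**Corollary 4.2.** *Let $\lambda$ be any complex weight of $\mathfrak{sl}_n$, and let $\mu=\lambda-\sum_{i=1}^{n-1}h_i(e_i-e_{i+1})$ be a weight of $L=L(\lambda)$. Then*
$$\prod_{i=1}^{n-1}\psi(h_i)\ \le\ \frac{\dim L_\mu}{\operatorname{Cap}_{\mu-\lambda}(\operatorname{ch}L)}\ \le\ 1.$$
*If $\mu=\sum_st_s\mu^s$ is a convex combination of weights of $L$, then*
$$\dim L_\mu\ \ge\ \prod_{i=1}^{n-1}\psi(h_i)\cdot\prod_s(\dim L_{\mu^s})^{t_s}.$$

**Proof.** The series $f=\operatorname{ch}L$ is dominated coefficientwise by $\prod_{i<j}(1-x_j/x_i)^{-1}$, so it converges when $x_1>\dots>x_n>0$.

Put $\alpha=\mu-\lambda$. Every exponent $\beta$ of $f$ satisfies $\beta_i+\dots+\beta_n\ge0$. So we may take $b_i=-\sum_{j>i}\alpha_j$, which gives $\alpha_i-b_i=h_{i-1}$. The quoted theorem gives the lower bound, and the upper bound is immediate.

For the last assertion, $f(x)\ge\dim L_{\mu^s}\,x^{\mu^s-\lambda}$ for each $s$. Taking the weighted geometric mean gives $\operatorname{Cap}_\alpha(f)\ge\prod_s(\dim L_{\mu^s})^{t_s}$. ∎

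## 5. Littlewood–Richardson coefficients

We now work over $\mathbb C$ and replace the torus by a finite product $G=\prod_pGL(V_p)$, where the $V_p$ are nonzero and finite-dimensional. Call $(G,A,M)$ a *good triple* if the following conditions hold.

* $A$ is a unital algebra on which $G$ acts rationally by automorphisms.
* $A$ is generated by the image of a $G$-map $\iota:E\to A$, where $E$ is a finite direct sum of modules of the form $\operatorname{Hom}(V_p,V_q)$, and $[\iota E,\iota E]\subseteq\mathbb C+\iota E$.
* $M$ is a simple $A$-module with a rational $G$-action satisfying $g(am)=g(a)g(m)$. Every simple $G$-module has finite multiplicity in $M$.

**Proposition 5.1.** *For a good triple, the matrix $\big(\dim(M\otimes V_p\otimes V_q)^G\big)_{p,q}$ is hyperbolic.*

**Proof.** Let $A_d$ be the span of the products of at most $d$ elements of $\iota E$, with $A_{-1}=0$. Then $[A_d,A_{d'}]\subseteq A_{d+d'-1}$.

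Put $W_{pq}=(M\otimes V_p\otimes V_q)^G$, and let $\sigma$ flip the last two factors. An arrow $p\to p'$ of degree $d$ is an element
$$u\in\big(A_d\otimes\operatorname{Hom}(V_p,V_{p'})\big)^G.$$
Let $X_u$ be its action on the first and second tensor factors. Then $Y_u$ is its action on the first and third.

For fixed $p,q,p',q'$, each element of
$$C_d=\big(A_d\otimes\operatorname{Hom}(V_p\otimes V_q,\,V_{p'}\otimes V_{q'})\big)^G$$
defines an operator $W_{pq}\to W_{p'q'}$, which we extend by zero.

*Claim: this operator lies in $B_d$.*

We use induction on $d$, starting from $C_{-1}=0$. Since $G$ is reductive, $C_d$ is spanned modulo $C_{d-1}$ by the images of the invariants in
$$E^{\otimes d}\otimes\operatorname{Hom}(V_p\otimes V_q,\,V_{p'}\otimes V_{q'}).$$
By the first fundamental theorem for general linear groups, these invariants are spanned by complete contractions, which match each vector slot with a covector slot of the same type (compare [LP]).

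Each summand of $E$ has one slot of each kind, and the last factor has two of each kind. A complete contraction therefore arranges the $d$ factors into two open chains and some closed cycles.

The restriction of $\iota$ to a summand of $E$ can be viewed as a $G$-invariant matrix with entries in $\iota E$. Up to the order in which entries are multiplied in $A$, the image of a complete contraction is thus
$$\operatorname{tr}(P_1)\cdots\operatorname{tr}(P_l)\;P\otimes P',\tag{6}$$
possibly followed by the flip. Here $P,P',P_1,\dots,P_l$ are composable products of these matrices, possibly empty, with $d$ matrices in total.

Changing the order of multiplication changes the result by an invariant with entries in $A_{d-1}$, that is, by an element of $C_{d-1}$. The element (6) acts as $X_uY_v$, where $u=\operatorname{tr}(P_1)\cdots\operatorname{tr}(P_l)P$ and $v=P'$. Both $X_uY_v$ and $\sigma X_uY_v$ lie in $B_d$. This proves the claim.

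Let $u=\sum_s a_s\otimes f_s$ and $v=\sum_t b_t\otimes g_t$ be arrows. Then $[X_u,Y_v]$ is the action of
$$\sum_{s,t}[a_s,b_t]\otimes f_s\otimes g_t\in C_{d(u)+d(v)-1}.$$
So (C) follows from the claim.

For (S), let $0\ne w\in W_{pq}$ and $w'\in W_{p'q'}$. Choose a linear form $\xi$ on $V_p\otimes V_q$ with $m_0=(1\otimes\xi)w\ne0$. Since $M$ is simple, we can write $w'=\sum_sa_sm_0\otimes z_s$ with $a_s\in A$ and $z_s\in V_{p'}\otimes V_{q'}$. Then $\zeta=\sum_sa_s\otimes z_s\xi$ sends $w$ to $w'$.

The map $\zeta\mapsto\zeta w$ is $G$-equivariant, so the invariant component of $\zeta$ also sends $w$ to $w'$. By the claim, $w'\in Bw$. Theorem 2.1 now applies. ∎

A weight of $G$ is an integer vector $\gamma=(\gamma^p)_p$ with $\sum_p\dim V_p$ coordinates. Define dominant weights and addable indices as in §1.3. For dominant $\gamma$, put
$$S_\gamma=\bigotimes_pS_{\gamma^p}V_p,\qquad m(\gamma)=\dim(M\otimes S_\gamma)^G.$$
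Put $m(\gamma)=0$ if $\gamma$ is not dominant.

**Theorem 5.2.** *Let $(G,A,M)$ be a good triple. For dominant $\gamma$, the matrix $\big(m(\gamma+e_a+e_b)\big)_{a,b\text{ addable}}$ is hyperbolic. For every weight $\eta$ and all indices $a,b$,*
$$m(\eta)^2\ge m(\eta+e_a-e_b)\,m(\eta-e_a+e_b).$$

**Proof.** We attach a flag quiver to each factor of $G$, as in [DW], and apply Proposition 5.1.

*The flag variety.* Split each $\gamma^p$ into maximal blocks of equal entries. The addable indices are exactly the first indices of the blocks, and we use them to label the blocks. Write $b\preceq a$ if $a$ and $b$ are addable indices of the same factor and $b\le a$.

Let $Q_a$ be a vector space whose dimension is the total size of the blocks $b\preceq a$. For the last block of the factor $p$, take $Q_a=V_p$. Let $a^-$ be the block preceding $a$ in its factor, with $Q_{a^-}=0$ if there is none. Put
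$$R=\bigoplus_a\operatorname{Hom}(Q_a,Q_{a^-}),\qquad\widetilde G=\prod_aGL(Q_a)=G\times K,$$
and let $\chi$ be the one-dimensional $\widetilde G$-module
$$\chi=\bigotimes_a\big(\det Q_a\otimes(\det Q_{a^-})^{-1}\big)^{\gamma_a}.$$

Let $R^\circ\subseteq R$ be the open set where all maps are surjective. Since $\dim Q_a>\dim Q_{a^-}$, its complement is empty or has codimension at least two. It is a principal $K$-bundle over the product $\mathrm{Fl}$ of the corresponding varieties of flags of quotients of the $V_p$.

The module $Q_a$ gives the tautological quotient bundle $\mathcal Q_a$ on $\mathrm{Fl}$. Put $\mathcal E_a=\ker(\mathcal Q_a\to\mathcal Q_{a^-})$. Then $\chi$ gives the line bundle $\mathcal L=\bigotimes_a(\det\mathcal E_a)^{\gamma_a}$.

Regular functions on $R^\circ$ extend to $R$. So for every finite-dimensional $\widetilde G$-module $Z$, with associated bundle $\mathcal Z$, there is an isomorphism of finite-dimensional $G$-modules
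$$(\mathbb C[R]\otimes Z)^K\cong H^0(\mathrm{Fl},\mathcal Z).\tag{7}$$

*A larger good triple.* Let $D(R)$ be the Weyl algebra of polynomial differential operators on $R$. It is generated by $R\oplus R^*$, and commutators of these generators are scalars. Put
$$\widetilde A=A\otimes D(R),\qquad\widetilde M=M\otimes\mathbb C[R]\otimes\chi,$$
where $\chi$ only twists the group action.

The module $\widetilde M$ is simple. Indeed, suitable derivatives take any nonzero element to $m_0\otimes1$ with $m_0\ne0$, and this element generates $\widetilde M$. Its multiplicities are finite by (7). So $(\widetilde G,\widetilde A,\widetilde M)$ is a good triple. By Proposition 5.1 and (7), the matrix
$$J_{ab}=\dim\big(M\otimes H^0(\mathcal L\otimes\mathcal Q_a\otimes\mathcal Q_b)\big)^G$$
is hyperbolic.

*A change of basis.* Suppose that $\delta$ is a weight that is weakly decreasing on each block. Put $\mathcal S_\delta=\bigotimes_aS_{\delta|a}\,\mathcal E_a$, where $\delta|a$ is the part of $\delta$ in block $a$. We use two cases of the Borel–Weil–Bott theorem [We, Ch. 4].

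* If $\delta$ is dominant, then $H^0(\mathcal S_\delta)=S_\delta$ and the higher cohomology vanishes.
* If $\delta_i=\delta_{i-1}+1$ for two consecutive indices of one factor, then all cohomology of $\mathcal S_\delta$ vanishes.

For $a\ne b$ we have $\mathcal L\otimes\mathcal E_a\otimes\mathcal E_b=\mathcal S_{\gamma+e_a+e_b}$, and this weight is dominant. For $a=b$ we have
$$\mathcal L\otimes\mathcal E_a\otimes\mathcal E_a=\mathcal S_{\gamma+2e_a}\oplus\mathcal S_{\gamma+e_a+e_{a+1}}.$$
The second summand occurs only when block $a$ has size at least two, and then its weight is dominant. If $\gamma+2e_a$ is not dominant, then $\gamma_{a-1}=\gamma_a+1$, so the first summand has no cohomology.

Thus none of these bundles has higher cohomology. Moreover, the matrix
$$J'_{ab}=\dim\big(M\otimes H^0(\mathcal L\otimes\mathcal E_a\otimes\mathcal E_b)\big)^G$$
is the sum of $\big(m(\gamma+e_a+e_b)\big)_{a,b}$ and a nonnegative diagonal matrix.

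The bundle $\mathcal Q_a$ has a $G$-equivariant filtration with quotients $\mathcal E_{a'}$ for $a'\preceq a$. The vanishing of higher cohomology and the exactness of $G$-invariants give
$$J_{ab}=\sum_{a'\preceq a,\ b'\preceq b}J'_{a'b'}.$$
So $J$ and $J'$ are congruent by a unitriangular matrix, and $J'$ is hyperbolic. Subtracting a positive semidefinite matrix cannot increase the number of positive eigenvalues. This proves the first assertion.

*The inequality.* We may assume that $a\ne b$ and that both weights $\eta\pm(e_a-e_b)$ are dominant. Their coordinatewise minimum $\gamma=\eta-e_a-e_b$ is then dominant. The weight $\gamma+e_a$ is the midpoint of the dominant weights $\gamma$ and $\gamma+2e_a$, so $a$ is addable. Likewise $b$ is addable. Now apply (5). ∎

**Proof of Theorem C.** Take $V_1,\dots,V_r$ of dimension $n$ and $G=\prod_sGL(V_s)$. Let
$$M=\operatorname{Sym}\big((V_1^*\oplus\dots\oplus V_{r-1}^*)\otimes V_r\big).$$
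This polynomial ring is a simple module over its Weyl algebra $A$. By the Cauchy formula,
$$M=\bigoplus_{\lambda^1,\dots,\lambda^{r-1}}\ \bigotimes_{s=1}^{r-1}\big((S_{\lambda^s}V_s)^*\otimes S_{\lambda^s}V_r\big),$$
where the sum runs over partitions with at most $n$ parts. Hence $(G,A,M)$ is a good triple, and $m(\gamma)=c(\gamma)$ whenever $\gamma^1,\dots,\gamma^{r-1}$ have nonnegative entries.

The function $c$ is unchanged if we add an integer $t$ to every entry of $\gamma^1,\dots,\gamma^{r-1}$ and subtract $(r-1)t$ from every entry of $\gamma^r$. For large $t$, all the weights in a given instance of Theorem C then lie in the range where $m=c$. Theorem 5.2 completes the proof. ∎

**Remark 5.3.** Theorem 5.2 also applies with $A=U(\mathfrak{gl}_{r+s})$, $G=GL_r\times GL_s$, and $M$ any irreducible Harish-Chandra module of $U(r,s)$. So the $K$-type multiplicities of every such module satisfy the log-concavity inequality along every root, compact or noncompact.
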